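# Removing the weight: stability and convergence of Galerkin marching-on-in-time for retarded integral equations and FEM–BEM coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** The convergence theory of space-time Galerkin boundary elements for waves requires a weight $e^{-2\sigma t}$ with $\sigma>0$, whereas computations use $\sigma=0$. We prove that the unweighted method is stable, uniformly in time, and converges for all finite-energy data. The result holds for every polynomial degree and for variable time steps. On polyhedra and smooth surfaces, no relation between the time steps and the spatial mesh is needed. On general Lipschitz surfaces an inverse inequality suffices. For degree $p$ in time, the energy error has order $p+\frac12$. On $C^2$ surfaces it has order $p+1$, which is optimal. One proof covers the acoustic single-layer and hypersingular equations, the electric field integral equation, elastodynamics, and symmetric FEM–BEM coupling.

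## 1. Introduction

Let $\Gamma$ be the boundary of a bounded Lipschitz open set $\Omega\subset\mathbb R^d$, $d\ge2$, with outward normal $\nu$. Let $\mathcal S,\mathcal D$ be the retarded layer potentials and $\mathcal V,\mathcal K,\mathcal K^t,\mathcal W$ the retarded boundary operators, as in [HS].

The space-time Galerkin method for $\mathcal V\lambda=g$ seeks a density $\lambda_h$, piecewise polynomial of degree $p$ in time with values in a boundary element space, such that
$$\int_0^T e^{-2\sigma t}\,\langle\mu,\partial_t(\mathcal V\lambda_h-g)\rangle\,dt=0\tag{1}$$
for all $\mu$ in the same space. With discontinuous polynomials, (1) is solved by marching on in time.

### Previous results

- **Weighted method.** Bamberger and Ha-Duong [BH] proved stability and convergence for $\sigma>0$. Their coercivity constant vanishes as $\sigma\to0$. See [HD2, JR, GMOSS] for later developments.
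- **Unweighted method.** Computations take $\sigma=0$, following Terrasse [T]. This is also the energetic method of Aimi et al. [A]. An energy identity bounds the discrete energy at the time nodes, and this underlies stable couplings such as [AJRT]. Coercivity is known in one space dimension [A, SUZ], and flat screens have been studied by Fourier analysis [HD1, A]. Recent discrete inf-sup results are one-dimensional [HLU]. The 2026 paper [SOGUG] still states its theory for $\sigma>0$ and computes with $\sigma=0$.
- **Other discretizations.** Spatial semidiscretization is understood without weights [S, HQSS]. Hassell and Sayas [HS] analyse a fully discrete symmetric FEM–BEM coupling by using convolution quadrature instead of Galerkin in time. They obtain second order for uniform steps.

To my knowledge, convergence of the unweighted method on general boundaries in two or three dimensions has not been proved, even for $p=0$.

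### What is new

Theorems 1 and 2 prove this convergence. For example, take $\sigma=0$ in (1), any Lipschitz polyhedron, any boundary element space with projection $P_h$, and any time mesh with largest step $\tau\le\tau_0(\Gamma,p)$. For causal $\lambda$,
$$\max_{t\le T}\|\nabla_{t,x}\mathcal S(\lambda-\lambda_h)\|_{L^2(\mathbb R^d)}\le C(1+T)\|\dot\lambda-P_h\dot\lambda\|_{L^1(H^{-1/2}(\Gamma))}+C\tau^{p+1/2}\|\partial_t^{p+1}\lambda\|_{L^1(L^2(\Gamma))},$$
where $C$ depends only on $\Gamma$ and $p$. For the transmission problem of [HS], the theorems give convergent schemes of arbitrarily high order with variable steps.

The obstacle is that the unweighted quadratic form equals the energy at the final time. It does not see a wave that is emitted and then reabsorbed. We show that a surface source which is polynomial in time cannot reabsorb its own wave within one step. At low frequencies this follows from unique continuation. At high frequencies it holds because little of the wave emitted at the start of a step lies on $\Gamma$ at its end.

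The test function in Section 5 adapts a device from Galerkin time stepping (see [W]). Lemma 8 is a compactness–uniqueness argument of the kind used in control theory. The first-order viewpoint follows [HQSS, HS].

## 2. Setting and results

### Fields and boundary conditions

Let $A_1,\dots,A_d$ be real symmetric $m\times m$ matrices. Assume that
$$A(\xi):=\sum_i\xi_iA_i=\sum_{c\in\mathcal C}c|\xi|\,P_c(\xi),$$
where $\mathcal C\subset\mathbb R$ is a fixed finite set and the $P_c$ are the spectral projections. They are smooth for $\xi\ne0$.

Let $H=H_{\rm int}\oplus L^2(\mathbb R^d;\mathbb R^m)$, with norm $\|\cdot\|$. The real Hilbert space $H_{\rm int}$ holds the interior unknowns of a coupled problem and is $\{0\}$ otherwise. The operator $A=0\oplus\sum A_i\partial_i$ is skew-adjoint on $H$. For $0<\tau\le1$ and $\psi\in D(A)'$, put
$$R_\tau=(\tau^{-1}-A)^{-1},\qquad|\psi|_\tau=\|R_\tau\psi\|.$$
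By the spectral theorem, $\tau|\psi|_1\le|\psi|_\tau\le|\psi|_1$, and $|\psi|_\tau$ decreases to $0$ as $\tau\to0$.

Let $X$ be a closed subspace of $D(A)'$, normed by $|\cdot|_1$, whose elements $\psi=(\psi_{\rm int},\psi_\Gamma)$ satisfy $\operatorname{supp}\psi_\Gamma\subset\Gamma$. Set
$$\mathcal G=\{(W,\Theta)\in H\times X:AW+\Theta\in H\},$$
with norm $\|W\|+\|AW+\Theta\|$. A *boundary condition* is a bounded linear map $M:\mathcal G\to X'$ such that
$$\langle\Theta,M(W,\Theta)\rangle=(AW+\Theta,W),\tag{2}$$
and such that $M(0,\Theta)=0$ implies $\Theta=0$. Section 3 puts the classical equations in this form.

Take $U_0\in H$, a volume source $f\in L^1(0,T;H)$, and a *density* $F$ that is piecewise $W^{1,1}$ with values in $X$. The equation
$$\dot U=AU+F+f,\qquad U(0)=U_0$$
has a unique solution $U\in C([0,T];H)$, by the proof of Lemma 3. We call $U$, together with its sources, a *field*. The function
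$$y(t)=M\Big(\int_0^tU,\int_0^tF\Big)$$
is continuous in $X'$. The boundary integral equation for $F$ is $y\equiv0$.

For $I=(a,a+\tau)$ and $\psi\in W^{1,1}(I;X)$, define the weak form of $\int_I\langle\psi,\dot y\rangle$ by
$$b_I(U;\psi)=\big[\langle\psi,y\rangle\big]_a^{a+\tau}-\int_I\langle\dot\psi,y\rangle\,dt.$$
Changing the lower limit in the definition of $y$ does not change $b_I$.

### The exact solution

Define $\mathcal AW=AW+\Theta$ whenever $(W,\Theta)\in\ker M$. This operator is single-valued, and it is skew-symmetric by (2).

To solve $(1\mp\mathcal A)W=g$, insert $W=(1\mp A)^{-1}(g\pm\Theta)$ into $M(W,\Theta)=0$. By (2), the resulting equation for $\Theta$ has quadratic form $\pm|\Theta|_1^2$, so Lax–Milgram applies. Hence $\mathcal A$ is skew-adjoint.

The *exact solution* $U$ is the mild solution of $\dot U=\mathcal AU+f$, $U(0)=U_0$. Its density is $F=\dot U-AU-f$. If $F\in W^{1,1}(0,T;X)$, then $U$ is a field with $y\equiv0$. If $U_0\in D(\mathcal A^2)$ and $f\in C([0,T];D(\mathcal A^2))$, then $F=(\mathcal A-A)U\in C^1([0,T];X)$.

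### The method

Fix $p\ge0$ and a partition $0=t_0<\dots<t_N=T$, with intervals $I_n$ of length $\tau_n$. Choose closed subspaces $X_n\subset X$. The unweighted Galerkin method seeks $F_h$ with $F_h|_{I_n}\in\mathbb P_p(I_n;X_n)$ whose field $U_h$, with data $U_0,f$, satisfies
$$b_{I_n}(U_h;\psi)=0\qquad\text{for all }\psi\in\mathbb P_p(I_n;X_n),\quad n=1,\dots,N.\tag{3}$$

We assume **one** of the following hypotheses.

**(H1)** $\Gamma$ is a finite union of compact subsets $\Gamma_i$ of embedded $C^1$ hypersurfaces. For $i\ne j$, the two tangent planes differ at every point of $\Gamma_i\cap\Gamma_j$.

**(H2)** Every $\psi\in X_n$ has $\psi_\Gamma=j\delta_\Gamma$ with $\tau_n^{1/2}\|j\|_{L^2(\Gamma)}\le C_{\rm inv}|\psi|_{\tau_n}$.

Hypothesis (H1) covers $C^1$ boundaries and all Lipschitz polyhedra, after merging coplanar faces. It imposes nothing on $X_n$. Hypothesis (H2) allows every Lipschitz boundary.

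The constants $C$ and $\tau_0\in(0,1]$ below depend only on $\Gamma$, the matrices $A_i$, $p$, $\|M\|$, and, under (H2), $C_{\rm inv}$. In both theorems we assume $\tau:=\max\tau_n\le\tau_0$.

**Theorem 1 (stability and convergence).**

1. For all $U_0\in H$ and $f\in L^1(0,T;H)$, problem (3) has a unique solution, and
$$\max_{0\le t\le T}\|U_h(t)\|\le C\big(\|U_0\|+\|f\|_{L^1(0,T;H)}\big).$$
2. Let $X_n=X_h$ for all $n$, with orthogonal projection $P_h:X\to X_h$. If $\tau\to0$ and $P_h\to I$ strongly, with $C_{\rm inv}$ fixed in case (H2), then $U_h\to U$ in $C([0,T];H)$.

For the rates, let $X_n=X_h$ and define
$$\mathrm{Err}=\max_t\|U-U_h\|+\max_n\sup_{I_n}|F-F_h|_{\tau_n}+\frac1{1+T}\max_t\Big|\int_0^t(F-F_h)\Big|_1,$$
$$\varepsilon_h=(1+T)\Big(|(I-P_h)F(0)|_1+\int_0^T|(I-P_h)\dot F|_1\,dt\Big).$$

**Theorem 2 (error estimates).**

1. If $0\le l\le p$ and $F\in W^{l+1,1}(0,T;X)$, then
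$$\mathrm{Err}\le C\varepsilon_h+C\sum_n\tau_n^{\,l}\int_{I_n}|F^{(l+1)}|_{\tau_n}\,dt.$$
2. If $F\in W^{p+1,1}(0,T;X)$ and $F_\Gamma=j\delta_\Gamma$ with $j\in W^{p+1,1}(0,T;L^2(\Gamma))$, then
$$\mathrm{Err}\le C\varepsilon_h+C\tau^{p+1/2}\int_0^T\big(|F^{(p+1)}|_1+\|j^{(p+1)}\|_{L^2(\Gamma)}\big)\,dt.$$
3. Let $\Gamma$ be $C^2$ and $F\in H^{p+1}(0,T;X)$. Suppose that $F_\Gamma=j\delta_\Gamma$, where $j\in H^{p+1}(0,T;H^1(\Gamma))$ takes values in the range of $A(\nu)$. Then
$$\mathrm{Err}\le C\varepsilon_h+C(1+T)^{1/2}\tau^{p+1}\big(\|F^{(p+1)}\|_{L^2(X)}+\|j^{(p+1)}\|_{L^2(H^1(\Gamma))}\big).$$
4. The order in part 3 is optimal. If $j^{(p+1)}\ne0$, there is $c_1>0$ such that, on all sufficiently fine uniform time meshes, the field of every piecewise polynomial density of degree $p$ differs from $U$ by at least $c_1\tau^{p+1}$ in $C([0,T];H)$.

The range condition in part 3 holds automatically in all the examples below.

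## 3. The classical schemes

### Equations of the first kind

Take $H_{\rm int}=\{0\}$ and $A=\begin{pmatrix}0&-L^*\\L&0\end{pmatrix}$, with densities acting in the first block. If $(W,\Theta)\in\mathcal G$, then $LW_1\in L^2$, so we may put
$$\langle\psi,M(W,\Theta)\rangle=\langle\psi,(W_1,0)\rangle.$$
Identity (2) follows from $(AW+\Theta,W)=\langle\Theta_1-L^*W_2,W_1\rangle+(LW_1,W_2)$. The second requirement on $M$ holds because $X\cap H=\{0\}$.

| Equation | $L$ | Field $U$ | First block of $F$ | Density space |
|---|---|---|---|---|
| Single layer | $\nabla$ | $(\dot u,\nabla u)$ | $\lambda\delta_\Gamma$ | $H^{-1/2}(\Gamma)$ |
| Hypersingular | $\operatorname{div}$ | $(\nabla u,\dot u)$ off $\Gamma$ | $-\dot\phi\,\nu\delta_\Gamma$ | $H^{1/2}(\Gamma)$ |
| Electric field | $-\operatorname{curl}$ | $(\mathbf E,\mathbf B)$ | $-\mathbf j\delta_\Gamma$ | $H^{-1/2}(\operatorname{div}_\Gamma)$ |
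| Isotropic elastic single layer | $\mathbb C^{1/2}\varepsilon$ | $(\dot{\mathbf u},\mathbb C^{1/2}\varepsilon(\mathbf u))$ | $\boldsymbol\lambda\delta_\Gamma$ | $H^{-1/2}(\Gamma)^d$ |

By the trace theorems, $|\cdot|_1$ is equivalent to the norm in the last column. Screens are included by restricting the support of the densities.

In the first row $u=u^{\rm inc}+\mathcal S\lambda$, and (3) is exactly (1) with $\sigma=0$ and $g=-\gamma u^{\rm inc}$. In the second row $u=u^{\rm inc}+\mathcal D\phi$, and (3) reads
$$\int_{I_n}\langle\mathcal W\phi_h-\partial_\nu u^{\rm inc},\mu\rangle\,dt=0,$$
where $\phi_h$ is continuous of degree $p+1$ in time and $\mu$ has degree $p$. For $p=0$ this is the scheme of [SOGUG].

General boundary data are included through liftings. Any $G\in W^{1,1}(H)\cap L^1(D(A))$ is an incident field, with $U_0=G(0)$ and $f=\dot G-AG$.

### Symmetric FEM–BEM coupling

Consider the problem of [HS]: $c_\Omega^{-2}\ddot u=\operatorname{div}(\kappa\nabla u)$ in $\Omega$, coupled to the free wave equation outside. The coefficients are bounded and uniformly positive, and $\kappa$ is symmetric. The data of the incident wave vanish near $\overline\Omega$. Write $\mathfrak m(u,w)=\int_\Omega c_\Omega^{-2}uw$.

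Let $\lambda,\phi$ be the Cauchy data of the total exterior field. Compared with [HS], this changes only the right-hand sides. Choose finite-dimensional spaces $\mathsf U_h\subset H^1(\Omega)$, $\mathsf X_h\subset H^{-1/2}(\Gamma)$ and $\mathsf Y_h\subset H^{1/2}(\Gamma)$. Assume that $\mathsf U_h$ contains the indicator of each component $\Omega_i$ of $\Omega$.

The unknowns $u_h,v_h\in\mathsf U_h$ and $\phi_h\in\mathsf Y_h$ are continuous of degree $p+1$ in time and vanish at $t=0$. The unknown $\lambda_h\in\mathsf X_h$ is discontinuous of degree $p$. For all test functions of degree $p$ with values in the corresponding spaces, we require
$$\begin{aligned}
&\textstyle\int_{I_n}\big[\mathfrak m(\dot v_h,w')+(\kappa\nabla u_h,\nabla w')-\langle\lambda_h,\gamma w'\rangle\big]=0,\qquad\int_{I_n}\mathfrak m(v_h-\dot u_h,z')=0,\\
&\textstyle\int_{I_n}\langle\lambda',\partial_t(\gamma u_h+\mathcal V\lambda_h-\frac12\phi_h-\mathcal K\phi_h-\gamma u^{\rm inc})\rangle=0,\\
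&\textstyle\int_{I_n}\langle\frac12\lambda_h+\mathcal K^t\lambda_h+\mathcal W\phi_h-\partial_\nu u^{\rm inc},\mu'\rangle=0.
\end{aligned}\tag{4}$$

To put this in our setting, take $H_{\rm int}=\nabla H^1(\Omega)\times L^2(\Omega)$ with squared norm $(\kappa q,q)+\mathfrak m(v,v)$. On the other components take $A(v^\star,q^\star)=(\operatorname{div}q^\star,\nabla v^\star)$. Let $X$ consist of all
$$\Theta=(\nabla w,\,z,\,-\lambda\delta_\Gamma,\,-\mu\nu\delta_\Gamma),\qquad(w,z,\lambda,\mu)\in H^1\times L^2\times H^{-1/2}\times H^{1/2},$$
that satisfy $\mathfrak m(z,1_{\Omega_i})=\langle\lambda,\gamma1_{\Omega_i}\rangle$ for every $i$. For $W=(q,v,v^\star,q^\star)$ define
$$\begin{aligned}\langle\Theta',M(W,\Theta)\rangle={}&\mathfrak m(z,w')+(\kappa q,\nabla w')-\langle\lambda,\gamma w'\rangle+\mathfrak m(v-w,z')\\&+\langle\lambda',\gamma w-\gamma^+v^\star\rangle-\langle(q^\star\cdot\nu)^-,\mu'\rangle.\end{aligned}$$
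The constraint makes this independent of the locally constant parts of $w$ and $w'$.

Membership in $\mathcal G$ means that $v^\star\in H^1(\mathbb R^d\setminus\Gamma)$ and $q^\star\in H(\operatorname{div},\mathbb R^d\setminus\Gamma)$, with exterior-minus-interior jumps $\mu$ and $\lambda$. Green's formula then gives (2). If $M(0,\Theta)=0$, then $\lambda=\mu=0$. Testing with $w'$ and then with $z'$ gives $z=0$ and $\nabla w=0$.

Let $X_h$ consist of the elements of $X$ with components in the discrete spaces. Testing (4) with $w'=1_{\Omega_i}$ times a polynomial shows that
$$F_h=(\nabla\dot u_h,\dot v_h,-\lambda_h\delta_\Gamma,-\dot\phi_h\nu\delta_\Gamma)$$
takes values in $X_h$. By the jump relations it solves (3). Its field is $(\nabla u_h,v_h,\dot u_h^\star,\nabla u_h^\star)$, where $u_h^\star=u^{\rm inc}+\mathcal D\phi_h-\mathcal S\lambda_h$.

For zero data, Theorem 1 gives $F_h=0$, and the second equation of (4) gives $u_h=0$. Thus the square system (4) is uniquely solvable, and both theorems apply to it.

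An approximation of $z$ can be corrected by local constants to meet the constraint. Hence $\varepsilon_h$ is controlled by the usual best-approximation errors of $(\dot u,\ddot u,\lambda,\dot\phi)$ and its time derivative.

### Hypothesis (H2) in acoustics

Let the surface part of $\psi$ be $(-\lambda\delta_\Gamma,-\mu\nu\delta_\Gamma)$. The corresponding part $(v^\star,q^\star)$ of $R_\tau\psi$ satisfies $\nabla v^\star=\tau^{-1}q^\star$ off $\Gamma$, and $v^\star$ has jump $\mu$. The trace inequality
$$\|\gamma w\|_{L^2(\Gamma)}^2\le C\tau\big(\|\nabla w\|^2+\tau^{-2}\|w\|^2\big),\tag{5}$$
applied on both sides of $\Gamma$, gives $\tau\|\mu\|_{L^2}^2\le C|\psi|_\tau^2$. Thus the hypersingular scheme needs no step-to-mesh condition on any Lipschitz boundary.

Now let $\lambda$ be piecewise polynomial on a shape-regular mesh with $\tau\le Ch_{\min}$. Multiply it by element bubbles and extend to a layer of width $\tau$. This produces $w\in H^1(\mathbb R^d)$ with
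$$\langle\lambda,\gamma w\rangle\ge\|\lambda\|_{L^2}^2,\qquad\|\nabla w\|+\tau^{-1}\|w\|\le C\tau^{-1/2}\|\lambda\|_{L^2}.$$
Hypothesis (H2) follows by duality.

## 4. Identities on one time step

In this section $I=(a,a+\tau)$ with $\tau\le1$. Put
$$N_I(\psi)=\int_I\big(\tau^{-1}|\psi|_\tau+|\dot\psi|_\tau\big)\,dt\ \ge\ \sup_I|\psi|_\tau.$$
Define $b_I^0$ in the same way as $b_I$, with $M$ replaced by
$$\langle\psi,M^0(W,\Theta)\rangle=\langle\psi,W-R_\tau\Theta\rangle+\tau^{-1}(R_\tau\psi,R_\tau\Theta).\tag{6}$$

**Lemma 3.** Every field satisfies
$$\sup_I\|U\|\le\|U(a)\|+\int_I\|f\|+3N_I(F),\tag{7}$$
$$b_I(U;F)=\tfrac12\|U(a+\tau)\|^2-\tfrac12\|U(a)\|^2-\int_I(f,U).\tag{8}$$
There is a skew-symmetric bilinear form $S_\tau$ on $X$ such that
$$b_I(U;\psi)=b_I^0(U;\psi)+\int_IS_\tau(\psi,F),\tag{9}$$
$$|b_I^0(U;\psi)|\le CN_I(\psi)\Big(\sup_I\|U\|+\int_I\|f\|\Big),\qquad|S_\tau(\psi,\psi')|\le C\tau^{-1}|\psi|_1|\psi'|_\tau.\tag{10}$$

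*Proof.* Write $R=R_\tau$. The function $Z=U-RF$ solves
$$\dot Z=AZ+\tau^{-1}RF-R\dot F+f.$$
Duhamel's formula gives existence, uniqueness and (7).

If $Z(a)\in D(A)$ and $F,f$ are smooth in time, then $\dot y=M(U,F)$, and (2) gives (8). The general case follows by density.

For $\psi\in X$ we have $(R\psi,\psi)\in\mathcal G$ and $AR\psi+\psi=\tau^{-1}R\psi$. Polarizing (2) between this pair and $(Z,0)$, for any $Z\in D(A)$, gives
$$\langle\psi,M(Z,0)\rangle=(R\psi,(\tau^{-1}+A)Z)=\langle\psi,Z\rangle.\tag{11}$$
Polarizing between $(R\psi,\psi)$ and $(R\psi',\psi')$ shows that
$$S_\tau(\psi,\psi')=\langle\psi,M(R\psi',\psi')\rangle-\tau^{-1}(R\psi,R\psi')$$
is skew-symmetric. Its bound follows from the boundedness of $M$.

Let $(W,\Theta)\in\mathcal G$ and $V=AW+\Theta$. Then $W-R\Theta=R(\tau^{-1}W-V)\in D(A)$. By (11),
$$\langle\psi,M(W,\Theta)\rangle=\langle\psi,M^0(W,\Theta)\rangle+S_\tau(\psi,\Theta),$$
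which gives (9). Since $(\tau^{-1}+A)R$ is unitary and $\|R\|\le\tau$,
$$|\langle\psi,M^0(W,\Theta)\rangle|\le3|\psi|_\tau(\tau^{-1}\|W\|+\|V\|).$$
Apply this with $W=\int_a^tU$ and $V=U(t)-U(a)-\int_a^tf$ to obtain (10). ∎

## 5. Coercivity on one time step

Let $\Pi$ be the $L^2$ projection in time onto polynomials of degree $p$ on each step. For $\theta\in\mathbb P_p(I_n;X_n)$, let $U_\theta$ be the field on $I_n$ with density $\theta$, zero initial value and $f=0$. Define
$$Q_\Lambda\theta=\Pi\Big(\big(\Lambda-\tfrac{t-t_{n-1}}{\tau_n}\big)\theta\Big).$$
For $\Lambda\ge2$, this map is symmetric and positive definite on $\mathbb P_p(I_n;X_n)$.

**Proposition 4.** There are $\Lambda\ge2$, $\tau_0$ and $C$ such that, whenever $\tau_n\le\tau_0$,
$$N_{I_n}(\theta)^2\le C\,b_{I_n}(U_\theta;Q_\Lambda\theta)\qquad\text{for all }\theta\in\mathbb P_p(I_n;X_n).$$

In this section we write $\tau=\tau_n$. The skew term in (9) vanishes for the test function $Q_\Lambda\theta$, because $\Pi$ can be dropped against $\theta$ and $S_\tau(\theta,\theta)=0$. We may therefore work with $b^0$.

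Rescale space and time by $1/\tau$, normalizing fields so that their $H$ norm is unchanged. The step becomes $(0,1)$, the boundary becomes $\Gamma/\tau$, and $|\cdot|_\tau$ becomes $|\cdot|_1$. The quantities $N$ and $b^0$ are unchanged. Hypothesis (H2) becomes $\|j\|_{L^2(\Gamma/\tau)}\le C_{\rm inv}|\psi|_1$. We use these variables for the rest of the section.

### 5.1 A scalar computation

Let $\Lambda_0=2(p+1)^2$ and $Q=Q_{\Lambda_0}$. For a complex polynomial $\theta$ of degree at most $p$ and for $\omega\in\mathbb R$, put
$$w_\omega(t)=\int_0^te^{i\omega(t-s)}\theta(s)\,ds,\qquad q_\omega(\theta)=\operatorname{Re}\int_0^1w_\omega\,\overline{Q\theta}\,dt.$$

**Lemma 5.** With norms in $L^2(0,1)$, we have $|q_\omega(\theta)|\le C\|\theta\|^2$ and $q_0(\theta)\ge c_p\|\theta\|^2$ for some $c_p>0$. For $|\omega|\ge1$,
$$\omega^2q_\omega(\theta)\ge\Big(\frac14-\frac C{|\omega|}\Big)\|\theta\|^2-\operatorname{Re}\big(e^{i\omega}\theta(0)\overline{Q\theta(1)}\big).\tag{12}$$

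*Proof.* The first bound is immediate.

The function $(I-\Pi)w_0$ is a multiple of the Legendre polynomial of degree $p+1$. Comparing leading coefficients gives $(I-\Pi)(t\theta)=(p+1)(I-\Pi)w_0$. Since $\theta=w_0'$, integration by parts yields
$$q_0(\theta)=\tfrac12(\Lambda_0-1)|w_0(1)|^2+\tfrac12\|w_0\|^2+(p+1)\|(I-\Pi)w_0\|^2\ge c_p\|\theta\|^2.$$

For $\omega\ne0$,
$$w_\omega(t)=\sum_{l=0}^p(i\omega)^{-l-1}\big(e^{i\omega t}\theta^{(l)}(0)-\theta^{(l)}(t)\big).$$
The integral $\int\theta\,\overline{Q\theta}$ is real, so the term $-\theta/(i\omega)$ contributes nothing to $q_\omega$. Integrating the oscillatory terms by parts, we find
$$\omega^2q_\omega(\theta)=B-\operatorname{Re}\big(e^{i\omega}\theta(0)\overline{Q\theta(1)}\big)+O(|\omega|^{-1})\|\theta\|^2,$$
where
$$\begin{aligned}B&=\operatorname{Re}\Big(\int_0^1\theta'\,\overline{Q\theta}+\theta(0)\overline{Q\theta(0)}\Big)\\
&=\tfrac12(\Lambda_0-1)|\theta(1)|^2+\tfrac12\Lambda_0|\theta(0)|^2+\tfrac12\|\theta\|^2-\operatorname{Re}\big(\theta(0)\overline{\Pi(t\theta)(0)}\big).\end{aligned}$$
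The Legendre expansion gives $|\Pi(t\theta)(0)|\le(p+1)\|\theta\|$. Young's inequality then gives $B\ge\frac14\|\theta\|^2$. ∎

Summing over components extends the lemma to polynomials with values in a Hilbert space. The last term of (12) is the interaction between the two ends of the step. We show next that it is small after integration over the frequencies.

### 5.2 High frequencies

Here $a(D)$ denotes the Fourier multiplier with symbol $a$, and the Fourier transform is unitary.

**Lemma 6.** Assume (H1). Let $a\in C_c^\infty(\mathbb R^d\setminus\{0\})$, $c\ne0$ and $\epsilon>0$. There are $\tau_0,k_0$ with the following property. If $\tau\le\tau_0$, $k\ge k_0$, and $g,g'\in L^2$ are supported within distance $1/k$ of $\Gamma/\tau$, then
$$|(a(D/k)e^{ic|D|}g,g')|\le\epsilon\|g\|\|g'\|.$$

*Proof.* We use small parameters $r,s,\delta$, chosen in that order.

*Step 1: localization.* For $b\in C_c^\infty(\mathbb R^d\setminus\{0\})$, the convolution kernel of $b(D/k)e^{ic|D|}$ is
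$$(k/2\pi)^d\int b(\xi)e^{ik(z\cdot\xi+c|\xi|)}\,d\xi.$$
Integrating by parts $d+1$ times shows that its $L^1$ norm is at most $C_{b,s}/k$ on the set
$$\{z:\ |z+c\xi/|\xi||\ge s\ \text{ for all }\xi\in\operatorname{supp}b\}.\tag{13}$$

Cut $g$ and $g'$ along unit cubes. By this kernel bound, pairs of cubes farther apart than $|c|+1$ contribute $O(1/k)\|g\|\|g'\|$ in total. Each cube belongs to boundedly many of the other pairs. We may therefore assume that $g,g'$ are supported in one ball of fixed radius. Splitting again, we may assume that each is supported within $1/k$ of a single piece $\Gamma_i/\tau$.

For $\tau\le\tau_0(\delta)$, these two pieces lie, within the ball, in $\delta$-Lipschitz graphs over hyperplanes with unit normals $\nu,\nu'$. If the pieces coincide, take $\nu'=\nu$. Otherwise (H1) and compactness give $|\nu\cdot\nu'|\le\vartheta_0<1$, with $\vartheta_0$ depending only on $\Gamma$. All constants below are uniform in $\nu,\nu'$.

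*Step 2: a bound for thin frequency sets.* Let $\ell_\nu(b)$ be the supremum of the measures of the intersections of $\operatorname{supp}b$ with lines parallel to $\nu$. We claim that
$$\|b(D/k)g\|^2\le\big(C\|b\|_\infty^2\,\ell_\nu(b)+C_b\delta\big)\|g\|^2.\tag{14}$$
The same bound then holds for $g'$ with $\nu'$.

Rescale to $k=1$ and flatten the graph by a shear $\Phi$ in the direction $\nu$. The shear preserves measure. The kernel $K_0$ of $|b|^2(D)$ is a Schwartz function, so for $\delta\le\frac12$,
$$|K_0(\Phi x-\Phi y)-K_0(x-y)|\le C_b\delta(1+|x-y|)^{-d-1}.$$
Replacing $g$ by $\tilde g=g\circ\Phi$ therefore changes the left side of (14) by at most $C_b\delta\|g\|^2$.

Choose coordinates with $\nu=e_d$. Then $\tilde g$ is supported in $|x_d|\le2$, and Cauchy–Schwarz gives
$$|\widehat{\tilde g}(\xi',\xi_d)|^2\le C\int|\mathcal F_{x'}\tilde g(\xi',x_d)|^2\,dx_d.$$
Multiply by $|b|^2$ and integrate to obtain (14).

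*Step 3: removing degenerate directions.* This step is needed only for different pieces. Write $\xi=\alpha\nu+\beta\nu'+\xi''$ with $\xi''\perp\nu,\nu'$. Let $0\le\chi\le1$ be smooth, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$.

The symbol $a\,\chi(\beta/r)$ has $\ell_{\nu'}\le4r$. By (14) applied to $g'$, its contribution is at most $(Cr^{1/2}+C_r\delta^{1/2})\|g\|\|g'\|$. Subtracting it, we may assume that $|\beta|\ge r$ on $\operatorname{supp}a$.

*Step 4: strips.* After a translation, $|\nu'\cdot x|\le s$ on $\operatorname{supp}g'$, provided $\delta$ and $1/k$ are small enough. For $i\in\mathbb Z$ set
$$\varphi(\xi)=c\,\frac{\nu'\cdot\xi}{|\xi|},\qquad g_i=g\,1_{\{is\le\nu'\cdot y<(i+1)s\}},\qquad a_i=a\,\chi\Big(\frac{\varphi-is}{3s}\Big).$$
Only $O(1/s)$ of the $g_i$ are nonzero.

If $x\in\operatorname{supp}g'$, $y\in\operatorname{supp}g_i$ and $\xi\in\operatorname{supp}(a-a_i)$, then $|\nu'\cdot(x-y+c\xi/|\xi|)|\ge s$. By (13), we may replace $a$ by $a_i$ when it acts on $g_i$, with total error $C_{r,s}k^{-1}\|g\|\|g'\|$. The supports of the $a_i$ overlap at most 13 times. The remaining expression is thus bounded by
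$$C\Big(\sum_i\|a_i(D/k)g_i\|^2\Big)^{1/2}\|g'\|.\tag{15}$$

It remains to bound $\ell_\nu(a_i)$. If the pieces coincide, only $|i|\le1$ occurs. Then $|\nu\cdot\xi|\le Cs$ on $\operatorname{supp}a_i$, so $\ell_\nu(a_i)\le Cs$.

If the pieces differ, put $\vartheta=\nu\cdot\nu'$. A direct computation gives
$$\partial_\alpha\varphi=c\,\frac{\vartheta|\xi''|^2-(1-\vartheta^2)\alpha\beta}{|\xi|^3}.$$
Fix a line parallel to $\nu$ with $|\beta|\ge r$, and a ball containing $\operatorname{supp}a$. On their intersection, $|\partial_\alpha\varphi|\ge C^{-1}r|\alpha-\alpha_0|$ for some $\alpha_0$, and $\varphi$ is monotone on each side of $\alpha_0$. Hence $\ell_\nu(a_i)\le C(s/r)^{1/2}$.

Insert (14) into (15) and collect the terms:
$$|(a(D/k)e^{ic|D|}g,g')|\le\Big(Cr^{1/2}+C(s/r)^{1/4}+C_{r,s}(\delta^{1/2}+k^{-1})\Big)\|g\|\|g'\|.$$
Choose $r$, then $s$, and finally $\delta$ and $k_0$. ∎

Fix a smooth dyadic partition $\sum_{k\in2^{\mathbb Z}}\chi_0(\xi/k)=1$, with $\chi_0\ge0$ supported in $\frac12\le|\xi|\le2$. For dyadic $K\ge1$, put $h_K(\xi)=\sum_{k\ge K}\chi_0(\xi/k)$. Then $h_K=0$ for $|\xi|\le K/2$ and $h_K=1$ for $|\xi|\ge K$.

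Fix also an even function $\varrho\in C_c^\infty(B_{1/2})$ with $\varrho\ge0$ and $\int\varrho=1$. Put $\varrho_k=k^d\varrho(k\,\cdot)$. Convolution with $\varrho_k$ has symbol $m_\varrho(\xi/k)$, and $m_\varrho\ge\cos1>\frac12$ on $|\xi|\le2$.

**Lemma 7.** Assume (H1) or (H2), and let $c\in\mathcal C\setminus\{0\}$ and $\epsilon>0$. For $\tau$ small enough and $K$ large enough, all $\psi,\psi'\in X_n$ satisfy
$$\Big|\int h_K(\xi)\,|\xi|^{-2}e^{ic|\xi|}\,P_c\hat\psi_\Gamma\cdot\overline{\hat\psi'_\Gamma}\,d\xi\Big|\le\epsilon|\psi|_1|\psi'|_1.$$

*Proof.* Set $g_k=\varrho_k*\psi_\Gamma$ and $g_k'=\varrho_k*\psi_\Gamma'$. These are supported within $1/k$ of $\Gamma/\tau$. With $a=\chi_0|\xi|^{-2}m_\varrho^{-2}P_c$, the integral equals
$$\sum_{k\ge K}k^{-2}(a(D/k)e^{ic|D|}g_k,g_k').$$

Since $\sum_{k\ge1}k^{-2}m_\varrho(\xi/k)^2\le C(1+|\xi|^2)^{-1}$, with $k$ dyadic, we have
$$\sum_{k\ge1}k^{-2}\|g_k\|^2\le C\|\psi_\Gamma\|_{H^{-1}}^2\le C|\psi|_1^2.$$
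Under (H1), apply Lemma 6 to each entry of $a$ and use Cauchy–Schwarz.

Under (H2), use $\int_{\Gamma/\tau}\varrho_k(x-y)\,dS(y)\le Ck$. Schur's test gives $\|g_k\|^2\le Ck\|j\|_{L^2}^2\le Ck|\psi|_1^2$. The sum is then at most $CK^{-1}|\psi|_1|\psi'|_1$. ∎

### 5.3 Low frequencies

The next lemma holds on every Lipschitz boundary.

**Lemma 8.** There is $\tau_0$ such that, for each $K\ge1$ and $\epsilon>0$, there is a constant $C_{K,\epsilon}$ with the following property. Let $\tau\le\tau_0$, and let $U\in C([0,1];L^2(\mathbb R^d))$ satisfy $U(0)=0$. Suppose that $\theta=\dot U-AU$ is supported on $\Gamma/\tau$ and is a polynomial of degree at most $p$ in time. Then
$$\|\varrho_K*\theta\|_{L^2((0,1)\times\mathbb R^d)}^2\le\epsilon\|U\|_{L^2((0,1)\times\mathbb R^d)}^2+C_{K,\epsilon}\|U(1)\|^2.$$

*Proof.* Let $L_\Gamma$ bound the local Lipschitz constants of $\Gamma$. Put
$$c_*=\max_{c\in\mathcal C}|c|,\qquad\ell=(c_*+1)\sqrt{1+L_\Gamma^2},\qquad R=\ell+3.$$
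Choose $\tau_0$ so that, in every ball of radius $R+c_*$, the set $\Gamma/\tau$ lies in an $L_\Gamma$-Lipschitz graph. It suffices to prove, for concentric balls with arbitrary centre, that
$$\|\varrho_K*\theta\|_{L^2((0,1)\times B_1)}^2\le\epsilon\|U\|_{L^2((0,1)\times B_R)}^2+C_{K,\epsilon}\|U(1)\|_{L^2(B_R)}^2.\tag{16}$$
The lemma then follows by summing over a lattice of centres and adjusting $\epsilon$.

Suppose that (16) fails. After translations, there are $U_i,\theta_i$ and graphs $G_i$ such that the left side equals $1$, the $U_i$ are bounded in $L^2((0,1)\times B_R)$, and $U_i(1)\to0$ in $L^2(B_R)$. Each $G_i$ meets $B_2$. Passing to a subsequence, $U_i\rightharpoonup U$ and the $G_i$ converge locally uniformly to an $L_\Gamma$-Lipschitz graph $G$.

Extend $U$ by zero outside $0<t<1$. Since $U_i(0)=0$ and $U_i(1)\to0$, the extension solves $\dot U=AU$ on $\mathbb R\times(B_R\setminus G)$. By finite speed of propagation, it vanishes wherever $\operatorname{dist}(x,G)>c_*$.

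Its Fourier transform in time satisfies $A\hat U=i\omega\hat U$ in $B_R\setminus G$. The assumption on $A(\xi)$ gives $A\prod_{c\ne0}(A^2-c^2\Delta)=0$. Hence, for $\omega\ne0$,
$$\prod_{c\ne0}(\omega^2+c^2\Delta)\,\hat U(\omega,\cdot)=0\qquad\text{in }B_R\setminus G.$$
This equation is elliptic, so $\hat U(\omega,\cdot)$ is real analytic there.

From any point of $B_2\setminus G$, move a distance $\ell$ vertically away from the graph. The segment stays in $B_R\setminus G$ and ends in an open set where $\hat U(\omega,\cdot)=0$. By analyticity, $\hat U(\omega,\cdot)=0$ on $B_2\setminus G$. Since $G$ has measure zero, $U=0$ on $(0,1)\times B_2$.

Each coefficient of the polynomial $\theta_i$ is obtained by testing against a fixed function in $C_c^\infty(0,1)$. At $x\in B_1$, the corresponding coefficient of $\varrho_K*\theta_i$ is therefore the integral of $U_i$ against a test function supported in $(0,1)\times B_2$. These coefficients are uniformly bounded and tend to zero pointwise. By dominated convergence, the left side of (16) tends to zero, a contradiction. ∎

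### 5.4 Proof of Proposition 4

Put $\|\theta\|_*^2=\int_0^1|\theta|_1^2\,dt$. On polynomials of degree $p$, this norm is equivalent to $N(\theta)$. By Plancherel,
$$\|\theta\|_*^2=\|\theta_{\rm int}\|_{L^2(0,1)}^2+\sum_c\int\frac{\|P_c\hat\theta_\Gamma(\cdot,\xi)\|_{L^2(0,1)}^2}{1+c^2|\xi|^2}\,d\xi.$$

On the range of $P_c(\xi)$, the operator $A$ acts as $i\omega$ with $\omega=c|\xi|$. There (6) becomes $\hat W-i\omega(1+\omega^2)^{-1}\hat\Theta$. Tested against $Q\theta$, the second term is purely imaginary. Taking real parts, we obtain
$$b^0(U_\theta;Q\theta)=q_0(\theta_{\rm int})+\sum_c\int q_{c|\xi|}\big(P_c\hat\theta_\Gamma(\cdot,\xi)\big)\,d\xi.$$

For the interior part and for $c=0$, use the lower bound on $q_0$. For $c\ne0$, split the integral with the weights $h_K$ and $1-h_K$.

On the first part use (12). Its last term is controlled by Lemma 7 with $\psi=\theta(0)$ and $\psi'=Q\theta(1)$. On the second part use $|q_\omega|\le C\|\cdot\|^2$ and $1-h_K\le4m_\varrho(\xi/K)^2$. For a sufficiently large fixed $K$ and all small $\tau$, this gives
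$$b^0(U_\theta;Q\theta)\ge c_0\|\theta\|_*^2-C\|\varrho_K*\theta_\Gamma\|_{L^2((0,1)\times\mathbb R^d)}^2$$
with $c_0>0$.

By (7), $\sup\|U_\theta\|\le C\|\theta\|_*$. Lemma 8 with $\epsilon$ small therefore yields
$$b^0(U_\theta;Q\theta)+C_1\|U_\theta(1)\|^2\ge\tfrac12c_0\|\theta\|_*^2.$$
By (8) and (9), $\|U_\theta(1)\|^2=2b^0(U_\theta;\theta)$. Since $Q\theta+2C_1\theta=Q_{\Lambda_0+2C_1}\theta$, the proposition holds with $\Lambda=\Lambda_0+2C_1$. ∎

## 6. Proofs of the theorems

We return to the original variables and write $b_n=b_{I_n}$ and $N_n=N_{I_n}$.

### Theorem 1, part 1

On $I_n$ write $U_h=U_\theta+Y$, where $\theta=F_h|_{I_n}$. The field $Y$ has initial value $U_h(t_{n-1})$, volume source $f$ and no density. Since $Q_\Lambda$ is invertible, (3) is equivalent to
$$b_n(U_\theta;Q_\Lambda\psi)=-b_n(Y;Q_\Lambda\psi)\qquad\text{for all }\psi\in\mathbb P_p(I_n;X_n).$$
Proposition 4 and Lax–Milgram give a unique solution. Taking $\psi=\theta$ and using Lemma 3, we get
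$$N_n(\theta)+\sup_{I_n}\|U_h\|\le C\Big(\|U_h(t_{n-1})\|+\int_{I_n}\|f\|\Big).$$

Testing (3) with $F_h$ and summing (8) gives
$$\|U_h(t_n)\|^2\le\|U_0\|^2+2\|f\|_{L^1}\max_t\|U_h\|.$$
These two inequalities imply the stability bound. The local constant is used only once, so it does not accumulate over the steps. ∎

### Theorem 2, parts 1 and 2

The error $E=U-U_h$ is a field with zero data and density $e=F-F_h$. It satisfies $b_n(E;\psi)=0$ for all discrete $\psi$. Put $E_*=\max_t\|E\|$ and split
$$e=\eta+\rho+\theta,\qquad\eta=(I-\Pi)F,\quad\rho=\Pi(I-P_h)F,\quad\theta=\Pi P_hF-F_h.$$
The projection $\Pi$ reproduces constants and is stable in $L^\infty$. Together with the inverse inequality for polynomials, this gives
$$(1+T)\big(\sup|\rho|_1+\operatorname{Var}\rho\big)\le C\varepsilon_h,\tag{17}$$
where $\operatorname{Var}$ is the total variation in $X$, including jumps.

*Within a step.* Write $E=U_\theta+Y$ on $I_n$, where $Y$ has initial value $E(t_{n-1})$ and density $\eta+\rho$. By Galerkin orthogonality and (9),
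$$b_n(U_\theta;Q_\Lambda\theta)=-b_n^0(Y;Q_\Lambda\theta)+\int_{I_n}S_{\tau_n}(\rho,Q_\Lambda\theta).$$
The skew term with $\eta$ vanishes because $\eta$ is orthogonal to polynomials of degree $p$. Proposition 4, Lemma 3 and (17) give
$$N_n(e)+\sup_{I_n}\|E\|\le C\big(\|E(t_{n-1})\|+N_n(\eta)+\varepsilon_h\big).\tag{18}$$

*At the nodes.* By (8) and Galerkin orthogonality,
$$\tfrac12\|E(t_n)\|^2=\sum_{i\le n}b_i(E;\rho)+\sum_{i\le n}b_i(E;\eta).\tag{19}$$

Since $A\int_0^tE+\int_0^te=E(t)$, the function $y$ associated with $E$ satisfies
$$\|y(t)\|_{X'}+\Big|\int_0^te\Big|_1\le C(1+T)E_*.\tag{20}$$
It is continuous and vanishes at $0$. Summation by parts and (17) bound the first sum in (19) by $C\varepsilon_hE_*$.

In the second sum the skew terms vanish, because $S_{\tau_i}(\eta,\eta)=0$ and $e-\eta$ is a polynomial on each step. By (10), this sum is at most $CE_*\sum_iN_i(\eta)$.

Combining (18)–(20) with Young's inequality gives
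$$\mathrm{Err}\le C\varepsilon_h+C\sum_nN_n(\eta).$$
Taylor's formula in the norm $|\cdot|_{\tau_n}$ gives
$$N_n(\eta)\le C\tau_n^{\,l}\int_{I_n}|F^{(l+1)}|_{\tau_n}\,dt.\tag{21}$$
This proves part 1.

For part 2, let $\psi_\Gamma=j\delta_\Gamma$. On the interior component and the component $c=0$, we have $|\cdot|_\tau=\tau|\cdot|_1$. On the other components, $|\cdot|_\tau$ is controlled by the norm dual to $(\|\nabla w\|^2+\tau^{-2}\|w\|^2)^{1/2}$. By (5),
$$|\psi|_\tau\le\tau|\psi|_1+C\tau^{1/2}\|j\|_{L^2(\Gamma)}.\tag{22}$$
Insert this into part 1 with $l=p$. ∎

### Theorem 1, part 2

For $U_0\in D(\mathcal A^2)$ and $f\in C([0,T];D(\mathcal A^2))$, we have $F\in C^1([0,T];X)$. Apply Theorem 2, part 1, with $l=0$. Both $\varepsilon_h$ and $\int_0^T|\dot F|_\tau\,dt$ tend to zero by dominated convergence.

Such data are dense in $H\times L^1(0,T;H)$. The exact and discrete solution operators are uniformly bounded, so convergence holds for all data. ∎

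### Theorem 2, part 3

We improve the bound on the second sum in (19) by using waves that travel along the normals.

Let $\zeta\in L^2(0,T;H^1(\Gamma))$ take values in the range of $A(\nu)$, and extend it by zero in time. In a tubular neighbourhood of $\Gamma$, define
$$Z_\zeta(x'+s\nu(x'),t)=\chi(s)\sum_{c\ne0}P_c(\nu(x'))\,\zeta(x',t+s/c).$$
Here $\chi$ is a fixed smooth cutoff with $\chi(0)=1$ and small support.

In these coordinates, $A$ equals $A(\nu)\partial_s$ plus tangential derivatives with bounded coefficients. Since $A(\nu)P_c=cP_c$, the time derivatives of $\zeta$ cancel in $f_\zeta=(\partial_t-A)Z_\zeta$. Consequently
$$\max_t\|Z_\zeta\|+\int_0^T\|f_\zeta\|\le C(1+T)^{1/2}\|\zeta\|_{L^2(H^1(\Gamma))}.\tag{23}$$
Moreover, $\int_0^tZ_\zeta$ belongs to $H^1(\mathbb R^d)$ and has trace $\int_0^t\zeta$, and
$$(\partial_t-A)(1_\Omega Z_\zeta)=1_\Omega f_\zeta+A(\nu)\zeta\,\delta_\Gamma.$$
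These statements follow by direct computation when $\zeta$ is smooth in time, and by density in general.

Now let $A(\nu)^+=\sum_{c\ne0}c^{-1}P_c(\nu)$ and take $\zeta=A(\nu)^+(I-\Pi)j$. Then $Z=(0,1_\Omega Z_\zeta)$ is a field with density $\eta$ and volume source $f_Z=(-\eta_{\rm int},1_\Omega f_\zeta)$. Put
$$\varepsilon_\tau=(1+T)^{1/2}\tau^{p+1}\big(\|F^{(p+1)}\|_{L^2(X)}+\|j^{(p+1)}\|_{L^2(H^1(\Gamma))}\big).$$
By (21)–(23) and Cauchy–Schwarz,
$$\max_t\|Z\|+\int_0^T\|f_Z\|+\max_nN_n(\eta)\le C\varepsilon_\tau.\tag{24}$$

By (11), $M((0,w),0)=0$ for $w\in H_0^1(\Omega)$, because the surface parts of all densities are supported on $\Gamma$. The interior trace of $\int_0^tZ$ is determined by $\int_0^t\eta$. Hence
$$M\Big(\int_0^tZ,\int_0^t\eta\Big)=\mathcal L\int_0^t\eta$$
for a time-independent linear map $\mathcal L$. This map is bounded on densities $\psi$ with $\psi_\Gamma=j_\psi\delta_\Gamma$, in the norm $|\psi|_1+\|j_\psi\|_{H^1(\Gamma)}$.

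The derivative $\mathcal L\eta$ is orthogonal to polynomials of degree $p$ on each step. Therefore $b_i(Z;e)=b_i(Z;\eta)$. Polarizing (8) between $E$ and $Z$ now gives
$$\sum_{i\le n}b_i(E;\eta)=(E(t_n),Z(t_n))-\int_0^{t_n}(f_Z,E)-\sum_{i\le n}b_i(Z;\eta).$$
By (24), and by (8) applied to $Z$, the right side is at most $C(\varepsilon_\tau E_*+\varepsilon_\tau^2)$. Use this in (19), and then apply (18), (20) and (24). The result is $\mathrm{Err}\le C(\varepsilon_h+\varepsilon_\tau)$. ∎

### Theorem 2, part 4

Let $E$ be the error produced by any piecewise polynomial density of degree $p$. Its density $e$ differs from $\eta$ by a piecewise polynomial of degree $p$.

Take $\zeta=(I-\Pi)j$. The field $Z=(0,Z_\zeta)$ has no density. By (11) and orthogonality in time,
$$\sum_nb_n(Z;e)=\|\zeta\|_{L^2(L^2(\Gamma))}^2.$$
The polarized form of (8), together with (23), gives
$$\|\zeta\|_{L^2(L^2(\Gamma))}^2\le C(1+T)^{1/2}\|\zeta\|_{L^2(H^1(\Gamma))}\max_t\|E\|.$$
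On uniform meshes, $\tau^{-p-1}\|(I-\Pi)j\|$ converges to a positive multiple of $\|j^{(p+1)}\|$ in each of these two norms. This follows from Taylor's formula for smooth $j$, and from density in general. Hence $\max_t\|E\|\ge c_1\tau^{p+1}$ for small $\tau$. ∎

## 7. Scope

The theorems concern exactly integrated Galerkin equations. The constants depend on $p$ and are not explicit, because Lemma 8 uses compactness. Two refinements remain open here: order $p+1$ on polyhedra, and removal of (H2) on Lipschitz boundaries that do not satisfy (H1). Second-kind equations and one-equation couplings are not covered.
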